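\documentclass[10pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{defn}[equation]{Definition}
\numberwithin{equation}{section}

\def\C{{\mathbb{C}}}
\def\N{{\mathbb{N}}}
\def\Z{{\mathbb{Z}}}
\def\Q{{\mathbb{Q}}}
\def\F{{\mathbb{F}}}
\def\E{{\mathbb{E}}}
\def\P{{\mathbb{P}}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\e}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\begin{document}

\title[Failure of the $L^1$ polynomial ergodic theorem]{Failure of the $L^1$ pointwise ergodic theorem along every nonlinear polynomial and along thin subsets of primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Bourgain's polynomial ergodic theorem fails on $L^1$ for every polynomial of degree at least two. The failure occurs in every aperiodic system and along every subsequence of the averages. This confirms a conjecture of LaVictoire. The method also settles the endpoint question for polynomial averages along the primes and the Piatetski--Shapiro primes, for all polynomials outside one explicit family.
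\end{abstract}

\maketitle

\section{Introduction and statement of results}

Let $T$ be an invertible measure preserving transformation of a standard probability space $(X,\mathcal B,\mu)$, and let $W:\Z\to\Z$ be a polynomial of degree $d$. Bourgain \cite{Bo} proved that the averages
\begin{align}\label{poly}
 \frac1N\sum_{n=1}^N f(T^{W(n)}x)
\end{align}
converge almost everywhere whenever $f\in L^r(X,\mu)$ and $r>1$. The corresponding theorem with $n$ restricted to the set $\mathbf P$ of primes is due to Bourgain, Wierdl \cite{Wi} and Nair \cite{Na}.

For $d=1$ the averages \eqref{poly} converge on $L^1$ by Birkhoff's theorem. Buczolich and Mauldin \cite{BM} discovered that convergence on $L^1$ fails for $W(n)=n^2$. LaVictoire \cite{LV} extended this to the powers $n^d$ and to the primes, and showed that the failure persists along any subsequence of the lengths $N$. His criterion has recently been applied to monomials in short intervals \cite{FMS} and to squares of primes \cite{Mo}. It requires the sequence to be spread almost evenly over the residue classes that it meets, and a general polynomial does not have this property. At the end of Section 3 of \cite{LV} he points out this obstruction and conjectures that persistent failure nevertheless occurs for every polynomial of degree at least two. To our knowledge the question has remained open even for $n^3+n$.

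Our first result proves the conjecture.

\begin{thm}\label{thmpoly}
Let $W:\Z\to\Z$ be a polynomial of degree $d\ge2$, let $T$ be aperiodic, and let $\mathcal N\subseteq\N$ be infinite. Then there is a nonnegative $f\in L^1(X,\mu)$ such that
\[
 \limsup_{N\in\mathcal N,\ N\to\infty}\frac1N\sum_{n=1}^N f(T^{W(n)}x)=\infty
 \quad\text{for $\mu$--almost every $x\in X$.}
\]
\end{thm}

Thus a nonconstant polynomial is good for the pointwise ergodic theorem on $L^1$ if and only if it is linear.

We turn to thin subsets of primes. Mirek \cite{Mi} studied the sets
\[
 \mathbf P_h=\{p\in\mathbf P: p=\lfloor h(n)\rfloor\text{ for some }n\in\N\},
\]
where $h$ belongs to Leitmann's class $\mathcal F_c$ of smooth functions growing roughly like $x^c$. The choice $h(x)=x^c$ gives the Piatetski--Shapiro primes. He proved the maximal and the pointwise ergodic theorem along $W(\mathbf P_h)$ for all $r>1$, provided that $1\le c<c_d$, where $c_d\le16/15$ is explicit. He then asked what happens for $r=1$.

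Call $W$ \emph{exceptional} if $0$ is the only multiple root of $W'$ and $W$ is not of the form $ax^d+b$. An example is $x^4+x^3$. An exceptional polynomial has $d\ge4$ and $W'(0)=W''(0)=0$.

\begin{thm}\label{thmprime}
Let $W:\Z\to\Z$ be a nonconstant polynomial which is not exceptional. Let $S=\mathbf P$, or let $S=\mathbf P_h$ with $h\in\mathcal F_c$ and $1\le c<16/15$. If $T$ is aperiodic and $\mathcal N\subseteq\N$ is infinite, then there is a nonnegative $f\in L^1(X,\mu)$ such that
\[
 \limsup_{N\in\mathcal N,\ N\to\infty}\frac1{|S\cap[1,N]|}\sum_{p\in S\cap[1,N]} f(T^{W(p)}x)=\infty
 \quad\text{for $\mu$--almost every $x\in X$.}
\]
\end{thm}

For monomials this can also be deduced from LaVictoire's criterion. We do not decide the case of exceptional polynomials at the primes. For positive results close to $L^1$ see Trojan \cite{Tr}.

Both theorems come from a statement about cyclic groups, which uses only the distribution of the underlying sequence in residue classes.

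\begin{defn}
A sequence of integers $(a_n)$ is of \emph{integer type} if it is equidistributed in $\Z/q\Z$ for every $q$. It is of \emph{prime type} if it is equidistributed in $(\Z/q\Z)^\times$ for every $q$. The pair $(W,(a_n))$ is \emph{admissible} if $(a_n)$ is of integer type and $d\ge2$, or if $(a_n)$ is of prime type and $W$ is nonconstant and not exceptional.
\end{defn}

For a periodic function $f$ on $\Z$ put $A_Nf(x)=\frac1N\sum_{n=1}^Nf(x+W(a_n))$. Our main result is the following strong failure of the weak type $(1,1)$ inequality.

\begin{thm}\label{thmmax}
Let $(W,(a_n))$ be admissible, let $\mathcal N\subseteq\N$ be infinite, and let $\e>0$. Then there are $Q\in\N$, a finite set $\mathcal N_0\subset\mathcal N$ and a function $f:\Z/Q\Z\to[0,\infty)$ such that
\[
 \frac1Q\sum_{x\in\Z/Q\Z}f(x)\le\e
 \quad\text{and}\quad
 \Big|\Big\{x\in\Z/Q\Z:\max_{N\in\mathcal N_0}A_Nf(x)\ge\tfrac12\Big\}\Big|\ge(1-\e)Q.
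\]
\end{thm}

We retain the basic idea of Buczolich and Mauldin \cite{BM}, in the form explained in \cite[Section 2]{LV}. One removes a function from a small set $A$ made of long intervals, and adds a second function whose averages of much greater length are concentrated on $A$. From $A$ these long averages still see the mean of the first function, and this is the source of the gain. The gain is small, so the averages of the second function must be nearly \emph{constant} on $A$. For squares this can be arranged, because all nonzero quadratic residues modulo a prime have the same number of square roots. For a general polynomial the number of solutions of $W(n)\equiv u\pmod q$ varies over many orders of magnitude, and the argument breaks down.

We use the critical points of $W$ instead. If $n$ is congruent to a critical point modulo $p$, which happens with probability about $1/p$, then $W(n)$ is determined modulo $p^2$. For a suitable function of period $p^2$, these values of $n$ produce a tall spike of constant height. Since $\sum1/p$ diverges, the spikes from many primes together carry a substantial mass.

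Two difficulties arise. First, the number of primes at which $n$ is critical is random, and the heights of the spikes multiply. Lemma \ref{lemloc} overcomes this by using different parts of the same mass at different averaging lengths. Second, the noncritical values of $n$ create an error which would normally swamp the spikes. We remove it with a Riesz product whose whole spectrum lies where the complete exponential sum of $W$ nearly vanishes. Such frequencies are found in Proposition \ref{propzero} by a monodromy argument.

Section \ref{secsch} solves a probabilistic model of the problem and contains no arithmetic. Section \ref{secexp} treats the exponential sums. In Section \ref{secmain} we prove the main lemma, which shows that every admissible pair imitates the model. Theorem \ref{thmmax} is proved in Section \ref{secmax}, and Theorems \ref{thmpoly} and \ref{thmprime} in Section \ref{secerg}.

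The group $\Z/q\Z$ always carries the uniform probability measure, and $\E$, $\P$ and $\|\cdot\|_r$ refer to that measure there. We write $A\lesssim B$ if $A\le CB$ for a constant $C$ depending only on $W$. The constants in $O(\cdot)$ may depend on further parameters when this is indicated.

\section{Schemes and their basic properties}\label{secsch}

A \emph{digit} is a random variable $y$ of one of two kinds. A \emph{label} is uniformly distributed on a finite set. A \emph{Poisson digit} with parameters $t>0$ and $R\ge1$ has the Poisson distribution with mean $t/R$. It carries a formal symbol $\sigma$ and the weight
\begin{align}\label{weight}
 w(y)=e^{-t}(1+R)^y,\qquad\text{which satisfies}\quad\E w(y)=1.
\end{align}

\begin{defn}
Let $y_1,\dots,y_n$ be an ordered list of independent digits. A \emph{term} is a formal product $\tau_1\cdots\tau_n$. Each $\tau_i$ is either a bounded nonnegative function of $y_i$ or, when $y_i$ is a Poisson digit, its symbol $\sigma_i$. A \emph{scheme} is a finite sum of terms.

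The \emph{mass} of a term is $\prod_i\E\tau_i$, with the convention $\E\sigma_i=1$. Its \emph{value at time} $k\in\{0,\dots,n\}$ is the random variable obtained as follows.
\begin{itemize}
\item For $i\le k$, replace a function $\tau_i$ by $\E\tau_i$, and replace $\sigma_i$ by $w(y_i)$.
\item For $i>k$, leave a function $\tau_i$ unchanged, and replace $\sigma_i$ by $0$.
\end{itemize}
The mass $\|F\|$ and the values $V_kF$ of a scheme $F$ are defined by additivity, and $V^*F=\max_{0\le k\le n}V_kF$.
\end{defn}

We say that $y_1,\dots,y_k$ have been \emph{averaged} at time $k$. Eventually $y_i$ will be a slowly varying function of period $q_i$, and $V_k$ will be an average whose length is large compared with $q_1,\dots,q_k$ but small compared with the later periods. The symbol $\sigma_i$ will be a highly concentrated function of mean one, whose long averages are close to $w(y_i)$.

Schemes on disjoint sets of digits can be multiplied, after their lists have been interleaved in any way. Masses and values then multiply. If $F$ contains no symbols, then $V_kF$ is its conditional expectation given $y_{k+1},\dots,y_n$.

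The \emph{type} of a term is the largest $i$ with $\tau_i=\sigma_i$, or $0$ if there is none. Write $F=\sum_{i=0}^nF_i$, where $F_i$ collects the terms of type $i$. Then
\begin{align}\label{type}
 V_kF_i=0\quad\text{for }k<i,\qquad \E V_kF_i=\|F_i\|\quad\text{for }k\ge i.
\end{align}

The aim of this section is the following.

\begin{prop}\label{propsch}
For every $\e>0$ there is a scheme $F$ with $\|F\|\le\e$ and $\P(V^*F\ge1)\ge1-\e$.
\end{prop}

The first lemma plays the role of the periodic rearrangement of \cite{BM,LV}.

\begin{lem}\label{lemflat}
Let $F$ be a scheme and $\eta>0$. There is a scheme $F'$ with $\|F'\|=\|F\|$ and $\P(V^*F'\ge1)\ge\P(V^*F\ge1)$, whose value at the final time is at least $\|F\|-\eta$ with probability at least $1-\eta$.
\end{lem}

\begin{proof}
List the digits of independent copies $F^{1},\dots,F^{M}$ of $F$ one copy after another, and then add a label $z\in\{1,\dots,M\}$. Put $F'=\sum_j\one_{\{z=j\}}F^{j}$. On the event $z=j$ we have $V^*F'\ge V^*F^{j}$. The final value of $F'$ is the mean of the final values of the copies. By \eqref{type} and the law of large numbers, it tends to $\|F\|$ in probability as $M\to\infty$.
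\end{proof}

The next lemma confines a scheme to an event of small probability, with almost no loss in the ratio of mass to probability.

\begin{lem}\label{lemloc}
Let $S$ be a scheme and $0<\eta<1$. There are a scheme $G$, a time $k_0$, a number $0<\gamma<\eta$ and an event $A$, depending on the digits of $G$, such that:
\begin{enumerate}
\item[(i)] $\one_{A^c}$ is a scheme without symbols, $\P(A)=\gamma$, and $V_k\one_{A^c}=1-\gamma$ for all $k\ge k_0$;
\item[(ii)] $\|G\|\le(1+\eta)\gamma\|S\|$;
\item[(iii)] $\P(\max_{k\ge k_0}V_kG\ge1\mid A)\ge\P(V^*S\ge1)-\eta$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $S$ have $n$ digits. Write $S=\sum_{i=0}^ns_i\widehat S_i$, where $\widehat S_i$ consists of terms of type $i$ and has mass one. Indices with $s_i=0$ are omitted throughout.

Put $\rho=(1+\eta)^{1/3}$. Choose $0<t<1$ and integers $m>m_0\ge1/t$ such that
\begin{align}\label{par1}
 e^{-t}(1-m_0/m)\ge\rho^{-1}.
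\end{align}
Let $I=\{m_0+1,\dots,m\}$, and let $\theta_a=1/(ta)\le1$ for $a\in I$. Since $\prod_{b=a+1}^m(1-1/b)=a/m$, we can fix $\kappa>0$ so small that, for all $a\in I$,
\begin{align}\label{par2}
 (1-\kappa)^{2m}\prod_{b=a+1}^m\big(1-\theta_b(t+\kappa)\big)\ge\frac a{\rho m},
\end{align}
with all factors positive. Three more parameters $M,R,M'$ will be chosen in Step 2, in this order.

\step{Step 1. The digits and the scheme.}
Consider the tree of words of length at most $n+1$ in the alphabet $I$, and attach $M$ leaves to each word of length $n+1$. A word of length $i$ has $\ell_i=M|I|^{n+1-i}$ leaves below it. To every leaf $\lambda$ we assign:
\begin{itemize}
\item a copy $y^\lambda=(y_1^\lambda,\dots,y_n^\lambda)$ of the digits of $S$, with the corresponding copies $\widehat S_i^\lambda$;
\item a label $z_\lambda\in\{1,\dots,M'\}$;
\item Poisson digits $y_{\lambda,z}$, $1\le z\le M'$, with parameters $t,R$, symbols $\sigma_{\lambda,z}$ and weights $w_{\lambda,z}$.
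\end{itemize}

These digits are ordered as follows. All the $y_{\lambda,z}$ come first, and $k_0$ is their number. We then traverse the words depth first, in lexicographic order. On entering a word of length $i\in\{1,\dots,n\}$, we append the digits $y_i^\lambda$ of all leaves $\lambda$ below it. On leaving a word of length $n+1$, we append the labels of its leaves.

Put $\xi_\lambda=\sum_z\one_{\{z_\lambda=z\}}\sigma_{\lambda,z}$. For a word $\nu$ of length $i\le n$ and $a\in I$ define
\[
 \Phi_{\nu,a}=1-\theta_a+\frac{\theta_a}{\ell_{i+1}}\sum_{\lambda\text{ below }\nu a}\xi_\lambda\widehat S_i^\lambda,
 \qquad
 \Phi_\nu=\prod_{a\in I}\Phi_{\nu,a}.
\]
The factors of $\Phi_\nu$ involve disjoint sets of digits, and each has mass one. Finally let
\[
 G=\rho^2\sum_{i=0}^n\frac{s_i\ell_it}{R}\sum_{|\nu|=i}\Phi_\nu,
 \qquad
 A=\{y_{\lambda,z_\lambda}\ge1\text{ for some leaf }\lambda\}.
\]
Given all the digits after time $k_0$, the event $A$ has probability $\gamma=1-\exp(-\ell_0t/R)$. This proves the identities in (i), and $\one_{A^c}$ is a scheme because the labels take finitely many values. Moreover $\|G\|=\rho^2\|S\|\ell_0t/R$.

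\step{Step 2. The remaining parameters.}
Let $E_1$ be the following event: for every $i\le n$ and every word of length $i+1$, the means of $V_i\widehat S_i(y^\lambda)$ and of $V_n\widehat S_i(y^\lambda)$ over the leaves $\lambda$ below that word are both at least $1-\kappa$. These variables have expectation one by \eqref{type}, and the number of words does not depend on $M$. So we can choose $M$ with $\P(E_1)\ge1-\eta/2$.

Next choose $R$ so large that $\gamma<\eta$ and $\ell_0t/R\le\rho\gamma$. This gives (ii).

Let $E_2$ be the event that $\frac1{M'}\sum_zw_{\lambda,z}\ge1-\kappa$ for every leaf $\lambda$. By \eqref{weight} we can choose $M'$ with $\P(E_2)\ge1-\eta\gamma/2$.

\step{Step 3. The values of $G$.}
Suppose that $A$, $E_1$ and $E_2$ occur, and let $\lambda$ be the first leaf with $y_{\lambda,z_\lambda}\ge1$. Fix $0\le k\le n$. Let $V$ denote the value at the moment just before the traversal enters the word of length $k+1$ above $\lambda$. This time is at least $k_0$. The averaged digits of $y^\lambda$ are exactly $y_1^\lambda,\dots,y_k^\lambda$, and $z_\lambda$ has not been averaged.

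Let $i\le k$, and let $\nu a$ be the word of length $i+1$ above $\lambda$. We estimate the factors of $V\Phi_\nu$. Keeping only the summand $\lambda$, we get
\[
 V\Phi_{\nu,a}\ge\frac{\theta_a}{\ell_{i+1}}\,e^{-t}R\;V_k\widehat S_i(y^\lambda).
\]
If $b<a$, then all digits of the leaves below $\nu b$ have been averaged. By $E_1$ and $E_2$,
\[
 V\Phi_{\nu,b}\ge1-\theta_b+\theta_b(1-\kappa)^2\ge(1-\kappa)^2.
\]
If $b>a$, then for each leaf below $\nu b$ exactly the first $i$ digits of its copy have been averaged, and its label has not. Every weight $w_{\lambda',z}$ is at least $e^{-t}$, so $E_1$ gives
\[
 V\Phi_{\nu,b}\ge1-\theta_b+\theta_be^{-t}(1-\kappa)\ge1-\theta_b(t+\kappa).
\]
We multiply these bounds and use \eqref{par2}, the identity $\ell_i=|I|\ell_{i+1}$, and \eqref{par1}. The result is
\[
 V\Phi_\nu\ge\frac{e^{-t}R}{\rho\,t\,m\,\ell_{i+1}}V_k\widehat S_i(y^\lambda)
 \ge\frac{R}{\rho^2t\ell_i}V_k\widehat S_i(y^\lambda).
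\]
Summing over $i\le k$ gives $VG\ge V_kS(y^\lambda)$. As $k$ was arbitrary,
\[
 \max_{k\ge k_0}V_kG\ge V^*S(y^\lambda)\quad\text{on }A\cap E_1\cap E_2.
\]
The event $A$ and the leaf $\lambda$ are determined by the digits $y_{\lambda',z}$ and $z_{\lambda'}$. These are independent of the copies of the digits of $S$, which determine $E_1$. Also $\P(E_2^c\mid A)\le\eta/2$. This proves (iii).
\end{proof}

\begin{proof}[Proof of Proposition \ref{propsch}]
Let $c_*$ be the infimum of the numbers $c$ with the following property: for every $\delta>0$ there is a scheme $S$ with $\|S\|\le c$ and $\P(V^*S\ge1)\ge1-\delta$. The constant scheme shows that $c_*\le1$. We must prove that $c_*=0$.

Fix $c_*<c<2$, $\delta>0$ and $0<\eta<1/10$, and choose $S$ as above. Let $G,A,\gamma$ be given by Lemma \ref{lemloc}, and put $g=(1+\eta)c$. We define schemes $F_l$, starting from $F_0=1$. Write $c_l=\|F_l\|$ and $\delta_l=\P(V^*F_l<1)$.

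Given $F_l$ with $c_l\le1$, let $F_l'$ be the scheme from Lemma \ref{lemflat}. List a fresh copy of the digits of $G$ after those of $F_l'$, and put
\[
 F_{l+1}=F_l'\,\one_{A^c}+\big(1+\eta-(1-\gamma)c_l\big)G.
\]
On $A^c$ the early times give $V^*F_{l+1}\ge V^*F_l'$. On $A$ we use the times in Lemma \ref{lemloc}(iii). At those times, by (i), the value of $F_l'\one_{A^c}$ is $1-\gamma$ times the final value of $F_l'$. With conditional probability at least $1-\eta$ this is at least $(1-\gamma)c_l-\eta$, and the second summand supplies what is missing to reach $1$. Therefore
\begin{align*}
 \delta_{l+1}&\le(1-\gamma)\delta_l+\gamma(\delta+2\eta),\\
 c_{l+1}&\le(1-\gamma)c_l+\gamma g\big(1+\eta-(1-\gamma)c_l\big).
\end{align*}
The first inequality gives $\delta_l\le\delta+2\eta$ for all $l$. The right side of the second is an affine function of $c_l$ with slope in $(0,1)$ and fixed point
\[
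 \bar c=\frac{(1+\eta)g}{1+(1-\gamma)g}\le1.
\]
Hence $c_l\le1$ for all $l$, and $\limsup_lc_l\le\bar c$.

Since $\gamma<\eta$, we have $\bar c\to c/(1+c)$ as $\eta\to0$. As $\delta$ was arbitrary, $c_*\le c/(1+c)$. Letting $c$ decrease to $c_*$ gives $c_*\le c_*/(1+c_*)$, so $c_*=0$.
\end{proof}

\section{Estimates for some exponential sums}\label{secexp}

In this section $d\ge3$, and the roots $x_1,\dots,x_{d-1}$ of $W'$ are simple. The critical values $v_i=W(x_i)$ may coincide. Let $\mathcal P$ be the set of primes that split completely in the number field generated by all the $x_i$ and all the $\sqrt{W''(x_i)/2}$. By Chebotarev's theorem, $\sum_{p\in\mathcal P}1/p=\infty$.

\begin{prop}\label{propzero}
Let $k\in\N$ and $\e>0$. For every sufficiently large $p\in\mathcal P$ there are $\xi_1,\dots,\xi_k\in\F_p$ such that:
\begin{enumerate}
\item[(i)] $\sum_jm_j\xi_j\ne0$ for every nonzero $m\in\{0,\pm1,\pm2\}^k$;
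\item[(ii)] if $\xi=\sum_jm_j\xi_j$ with a nonzero $m\in\{0,\pm1\}^k$, then
\[
 \Big|\sum_{x\in\F_p}e^{2\pi i\xi W(x)/p}\Big|\le\e\sqrt p.
\]
\end{enumerate}
\end{prop}

The statement is false for $d=2$, where the sums are Gauss sums. The proof uses the standard theory of $\ell$--adic sheaves. Independence arguments like that of Step 3 go back to Katz \cite{Ka}; see also \cite{FKM}.

\begin{proof}
Let $p\in\mathcal P$ be large and put $\psi(x)=e^{2\pi ix/p}$. Fix a prime $\ell\ne p$ and identify $\overline\Q_\ell$ with $\C$.

\step{Step 1. The sheaf.}
For a polynomial $U$ over $\F_p$ of degree $2\le n<p$, let $\mathcal G_U$ be the restriction to $\mathbb G_m$ of the Fourier transform of $U_*\overline\Q_\ell$. We use the following facts; see \cite[\S\S2.3--2.5]{La} and \cite[Chapter 7]{Ka}.
\begin{itemize}
\item $\mathcal G_U$ is lisse of rank $n-1$ and pure of weight one. Its Frobenius trace at $\xi$ is $-\sum_x\psi(\xi U(x))$. Its dual is geometrically isomorphic to its pullback under $\xi\mapsto-\xi$.
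\item $\mathcal G_U$ is tame at $0$. The eigenvalues of a generator of the tame inertia are the $n$-th roots of unity other than $1$, each occurring once.
\item (Laumon's stationary phase formula.) Suppose that the critical points of $U$ lie in $\F_p$. Then $\mathcal G_U$, as a representation of the decomposition group at $\infty$, is a direct sum of contributions from the critical points. The contribution of $x_0$ is $\mathcal L_{\psi(U(x_0)\xi)}$ tensored with a representation depending only on the formal germ of $U-U(x_0)$ at $x_0$.
\end{itemize}

Since $W''(x_i)/2$ is a nonzero square in $\F_p$, we have $W=v_i+X^2$ for a formal coordinate $X$ at $x_i$ defined over $\F_p$. So $x_i$ contributes $\mathcal L_{\psi(v_i\xi)}\otimes\mathcal G_{x^2}$. Put
\[
 \mathcal H=\mathcal G_W\otimes\mathcal G_{x^2}^{\vee}.
\]
This sheaf is pure of weight zero. Its trace function $\Theta$ satisfies $|\Theta(\xi)|=p^{-1/2}|\sum_x\psi(\xi W(x))|$, and it has three properties:
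\begin{enumerate}
\item[(a)] the decomposition group at $\infty$ acts as on $\bigoplus_i\mathcal L_{\psi(v_i\xi)}$;
\item[(b)] the inertia at $0$ is tame, and a generator acts by an element $u$ with the distinct eigenvalues $-\zeta$, where $\zeta^d=1$ and $\zeta\ne1$;
\item[(c)] $\mathcal H^\vee$ is geometrically isomorphic to the pullback of $\mathcal H$ under $\xi\mapsto-\xi$.
\end{enumerate}
Let $G\subseteq\mathrm{GL}_{d-1}(\C)$ be the geometric monodromy group of $\mathcal H$. Its identity component $G^0$ is semisimple, by \cite[1.3.9 and 3.4.1]{De}.

\step{Step 2. An element of trace zero.}
We first show that $u\in G^0$. Some finite subgroup of $G$ meets every component \cite[Lemme 5.11]{BS}. By Jordan's theorem this subgroup has an abelian normal subgroup of index bounded in terms of $d$. So, for large $p$, the group $G/G^0$ has a normal Sylow $p$-subgroup. The quotient by it has order prime to $p$, and by (a) the corresponding covering of $\mathbb G_m$ is unramified at $\infty$. The affine line has no nontrivial connected covering with group of order prime to $p$. Hence $G/G^0$ is a $p$-group. Since $u^{2d}=1$, it follows that $u\in G^0$.

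Let $D$ be the identity component of the centralizer of $u$ in $G$. The eigenvalues of $u$ are distinct, so $D$ is a torus which is diagonal in an eigenbasis of $u$. We write its elements as $(t_\lambda)$, indexed by the eigenvalues $\lambda$ of $u$. The semisimple element $u$ lies in a maximal torus of $G^0$, so $u\in D$.

The map $\xi\mapsto-\xi$ fixes $0$ and acts trivially on the tame inertia group there. Hence (c) provides a matrix $B$ such that $\iota(g)=B\,{}^t\!g^{-1}B^{-1}$ is an automorphism of $G$ with $\iota(u)=u$. It preserves $D$, and the identity $\iota(u)=u$ forces
\[
 \iota(t)_\lambda=1/t_{1/\lambda}\qquad(t\in D).
\]
Let $D_c$ be the maximal compact subgroup of $D$. It is connected and contains $u$. For $t\in D_c$ the number
\[
 \tr\big(t\,\iota(t)\big)=\sum_\lambda t_\lambda/t_{1/\lambda}
\]
is real, because the summands for $\lambda$ and $1/\lambda$ are conjugate. At $t=1$ it equals $d-1$. At $t=u$ it equals $\sum_{\zeta\ne1}\zeta^2=-1$; this is where $d\ge3$ is used. By connectedness there is $g_0\in D_c\subset G^0$ with $\tr g_0=0$.

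\step{Step 3. Independence.}
Let $\mathcal M$ contain one vector from each pair $\pm m$ of nonzero vectors in $\{0,\pm1\}^k$. For $b\in\Z^k$ put
\[
 \xi_j(s)=s^j+b_j,\qquad h_m(s)=\sum_{j=1}^km_j\xi_j(s).
\]
Any two elements of $\mathcal M$ are linearly independent. So for $b$ outside a proper algebraic subset, the nonconstant polynomials $h_m$, $m\in\mathcal M$, are squarefree and pairwise coprime. Fix such a $b$. These properties persist modulo large primes $p$.

Let $\mathbf G\subseteq G^{\mathcal M}$ be the geometric monodromy group of $\bigoplus_mh_m^*\mathcal H$, on the open set where no $h_m$ vanishes. We claim that
\begin{align}\label{indep}
 (G^0)^{\mathcal M}\subseteq\mathbf G.
\end{align}
Let $N_m$ be the intersection of $\mathbf G$ with the $m$-th factor. The projection of $\mathbf G$ to this factor has finite index in $G$, so $G^0$ normalizes $N_m$. The inertia at a root of $h_m$ acts trivially in the other factors, so $N_m$ contains a conjugate $u'\in G^0$ of $u$. Suppose that a simple factor $H$ of $G^0$ is not contained in $N_m$. Then $H\cap N_m$ is finite, and it contains the connected set of commutators $[h,u']$, $h\in H$. Thus $H$ centralizes $u'$. This is impossible, since the centralizer of $u'$ is abelian. Hence \eqref{indep} holds.

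The arithmetic monodromy group of $\bigoplus_mh_m^*\mathcal H$ is also $\mathbf G$. Indeed, by (a), the decomposition group at $s=\infty$ acts through the Galois group of the covering $Y_j^p-Y_j=\xi_j(s)$, $1\le j\le k$. This covering is totally ramified at $\infty$, because every nontrivial $\F_p$-linear combination of the $\xi_j$ has positive degree prime to $p$. So some element of degree one acts trivially.

\step{Step 4. Equidistribution.}
Let $\mathbf K$ be a maximal compact subgroup of $\mathbf G$. Let $\Psi$ be a fixed polynomial in $|\mathcal M|$ complex variables and their conjugates. Each monomial of $\Psi$, evaluated at $(\Theta(h_m(s)))_m$, is the trace function of a tensor product of the sheaves $h_m^*\mathcal H$ and their duals. Its rank, its number of singularities and its Swan conductors are bounded independently of $p$. The Riemann hypothesis \cite[3.3.1]{De} and the Grothendieck--Ogg--Shafarevich formula therefore give
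\begin{align}\label{equi}
 \frac1p\sum_{s}\Psi\big((\Theta(h_m(s)))_m\big)=\int_{\mathbf K}\Psi\big((\tr g_m)_m\big)\,dg+O_{\Psi,k,d}(p^{-1/2}),
\end{align}
where $s\in\F_p$ runs over the points at which no $h_m$ vanishes.

By \eqref{indep}, $\mathbf K$ contains a conjugate of $(g_0,\dots,g_0)$, all of whose components have trace zero. After conjugation $\mathbf K$ lies in $\mathrm U(d-1)^{\mathcal M}$, so it is covered by a bounded number of translates of any of its balls of a given radius. Consequently the set $\{g\in\mathbf K:\max_m|\tr g_m|\le\e/2\}$ has Haar measure at least some $\delta=\delta(\e,k,d)>0$, whatever $p$ is.

Take a continuous cutoff with values in $[0,1]$ which equals one on the polydisc of radius $\e/2$ and vanishes outside the polydisc of radius $\e$. Approximate it uniformly by a polynomial on the polydisc of radius $d$, and apply \eqref{equi}. For large $p$ we obtain at least $\delta p/2$ values of $s$ with $\max_m|\Theta(h_m(s))|\le\e$. For each of them $\xi_j=\xi_j(s)$ satisfies (ii), since changing the sign of $\xi$ conjugates the sum. Only $O_k(1)$ values of $s$ violate (i).
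\end{proof}

\section{The main lemma}\label{secmain}

Fix an admissible pair. All moduli below are coprime to the denominators of the coefficients of $W$. For a function $f$ on $\Z/q\Z$ put
\[
 Kf(x)=\E_nf(x+W(n)),
\]
where $n$ is uniform on $\Z/q\Z$ in the integer case, and on $(\Z/q\Z)^\times$ in the prime case. Then $A_Nf\to Kf$ uniformly as $N\to\infty$. By the Chinese remainder theorem, $K(f_1f_2)=Kf_1\cdot Kf_2$ when $f_1$ and $f_2$ have coprime periods.

If the least prime factor $p_0$ of $q$ is large, then
\begin{align}\label{decay}
 \|Kf-\E f\|_2\lesssim p_0^{-1/2}\|f\|_2.
\end{align}
Indeed, $K$ is a Fourier multiplier which factors over the primes dividing $q$. At a frequency with denominator $p$ it is $O(p^{-1/2})$, by Weil's bound. At a frequency with denominator $p^j$, $j\ge2$, only the critical points of $W$ modulo $p$ contribute, so it is $O(1/p)$.

\begin{lem}\label{lemmain}
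Let $R\ge1$ and $\e>0$. There is an infinite family of pairwise coprime moduli $q$, with numbers $0<\pi_q\le\e$ satisfying $\sum_q\pi_q=\infty$, such that the following holds. For each $q$ there are a set $B_q\subset\Z/q\Z$ and a function $f_q\ge0$ on $\Z/q\Z$ with $\E f_q=1$ and
\begin{gather}
 |R\,\P(B_q)-\pi_q|\le\e\pi_q,\qquad\P\big(B_q\,\triangle\,(B_q+1)\big)\le\e\pi_q,\label{main1}\\
 Kf_q=1-\pi_q+R\one_{B_q}+u_q+v_q,\label{main2}
\end{gather}
where $\E u_q=0$, $\|u_q\|_2^2\le\e\pi_q$ and $\|v_q\|_1\le\e\pi_q$.
\end{lem}

\begin{proof}
Let $\delta>0$ be small in terms of $R$, $\e$ and $W$. We drop the subscript $q$.

\step{Case 1. $W=a(x-b)^d+c$ with rational $a,b,c$.}
This covers all admissible pairs with $d\le2$, and it is the situation treated in \cite{BM,LV}. We first find $q$, with all prime factors as large as we please, and a set $\Lambda\subset\Z/q\Z$ of density $1/s\le\delta^2$ with two properties. The law of $W(n)$ is within $\delta$ of the uniform law on $\Lambda$ in total variation, and
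\begin{align}\label{pair}
 \sum_{0<|h|<l}|\Lambda\cap(\Lambda-h)|\lesssim|\Lambda|\,l/s\qquad\text{for }1\le l\le s.
\end{align}

If $d\ge2$, fix $\omega$ with $d^\omega\ge\delta^{-2}$. Let $q$ be a product of $\omega$ distinct primes $p\equiv1\pmod d$, all very large in terms of $\omega$ and $\delta$, and put $\Lambda=\{ay^d+c:(y,q)=1\}$. Modulo each $p$, and for $0<|h|<p$, the proportion of $y\in\Lambda$ with $y+h\in\Lambda$ is $1/d+O(p^{-1/2})$. This gives \eqref{pair}.

If $d=1$, the sequence is of prime type. Take a squarefree $q$ with $s=q/\phi(q)\ge\delta^{-2}$, where $\phi$ is Euler's function, and put $\Lambda=W((\Z/q\Z)^\times)$. Then $|\Lambda\cap(\Lambda-h)|\le|\Lambda|s^{-1}|h|/\phi(|h|)$, and \eqref{pair} follows since $h/\phi(h)$ is bounded on average.

Now let $l=\lceil\delta s\rceil$, let $Z(x)$ be the number of $y\in\Lambda$ with $x+y\in[0,l)$ modulo $q$, and put $B=\{Z\ge1\}$. We have $\E Z=l/s=\delta+O(\delta^2)$, and $\E Z(Z-1)\lesssim\delta^2$ by \eqref{pair}. Hence $\|Z-\one_B\|_1\lesssim\delta^2$. Also $\P(B\triangle(B+1))\le2/s\le2\delta^2$. Put
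\[
 \pi=R\delta,\qquad f=1-\pi+\pi\,\frac ql\,\one_{[0,l)}.
\]
Then $Kf$ differs from $1-\pi+\pi(s/l)Z$, and hence from $1-\pi+R\one_B$, by $O(\delta\pi)$ in $L^1$. So \eqref{main1} and \eqref{main2} hold with $u=0$. There are infinitely many pairwise coprime choices of $q$, all with the same $\pi$.

\step{Case 2. All other admissible pairs.}
Here $d\ge3$. If $W'$ has only simple roots, put $j=2$ and let $p$ run over $\mathcal P$. Otherwise put $j=3$ and let $p$ run over the primes that split completely in the splitting field of $W'$. Let $\mathcal C$ be the set of roots of $W'$ of multiplicity at least $j-1$, with $0$ removed in the prime case. Put $\kappa=|\mathcal C|$. Admissibility ensures that $\kappa\ge1$.

We take $q=p^j$ with $p$ large. We embed the splitting field in $\Q_p$ and use this embedding to reduce algebraic numbers modulo $q$. For $x\in\mathcal C$, Taylor's formula gives
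\begin{align}\label{atom}
 n\equiv x\pmod p\quad\Longrightarrow\quad W(n)\equiv W(x)\pmod{p^j}.
\end{align}
Let $p'=p$ in the integer case and $p'=p-1$ in the prime case, and put $\pi=\kappa/p'$. The sum of these numbers diverges, by Chebotarev's theorem.

\smallskip\emph{The distribution modulo $p$.}
The numbers $1$ and $W(x)$, $x\in\mathcal C$, generate a free abelian group of finite rank. Choose a box $\Phi$ in this group with $|\Phi|\ge2\kappa$ and
\begin{align}\label{folner}
 |\Phi\,\triangle\,(\Phi+h)|\le\delta|\Phi|\qquad\text{for }h=1\text{ and for }h=W(x),\ x\in\mathcal C.
\end{align}
For large $p$ it injects into $\Z/q\Z$. Put $H=R|\Phi|/\kappa\ge2$.

We next define a function $\varphi\ge0$ on $\F_p$ with mean one. If $j=3$, let $\varphi=1$. If $j=2$, choose $k$ with $H^{3/2}(23/24)^k\le\delta^2$. Apply Proposition \ref{propzero} with $\delta2^{-k-2}$ in place of $\e$, and let $\varphi$ be the Riesz product
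\[
 \varphi(r)=\prod_{i=1}^k\big(1+\cos(2\pi\xi_ir/p)\big),
\]
where $2\pi$ has its usual meaning. Part (i) of the proposition gives $\E\varphi=1$. Together with the inequality $\sqrt{1+y}\le1+y/2-y^2/12$, valid for $|y|\le1$, it also gives $\E\sqrt\varphi\le(23/24)^k$. Since $\varphi\le2^k$, part (ii) gives
\begin{align}\label{noise}
 \|K\varphi-1\|_2\le\delta p^{-1/2}
\end{align}
for large $p$. In the prime case, omitting $n=0$ changes each exponential sum by only $1$. For $j=3$ the bound \eqref{noise} is trivial.

Put $n_r=\lfloor p^{j-2}\varphi(r)/H\rfloor$ and $\varphi_0(r)=Hp^{2-j}n_r$. If $j=3$, then $|\varphi-\varphi_0|\le H/p$. If $j=2$, then $|\varphi-\varphi_0|^2\le\min(H,\varphi)^2\le H^{3/2}\sqrt\varphi$. In both cases $\|\varphi-\varphi_0\|_2\le\delta$. So \eqref{decay} and \eqref{noise} yield
\begin{align}\label{noise2}
 |\E\varphi_0-1|\le\delta,\qquad\|K\varphi_0-\E\varphi_0\|_2\lesssim\delta p^{-1/2}.
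\end{align}

\smallskip\emph{The set $B$.}
From now on the constants in $O(\cdot)$ may depend on $R$, $\Phi$ and $k$, but not on $p$. Choose $Y\subset\Z/q\Z$ with exactly $n_r$ points in each class $r$ modulo $p$, such that the sets $y+\Phi$, $y\in Y$, are disjoint. When $j=3$ we require in addition that the points of $Y$ be distinct modulo $p^2$.

This can be done one point at a time. The class $r$ has $p^{j-1}$ elements. Disjointness excludes at most $|\Phi|^2\max_{r'}n_{r'}=O(p^{j-2})$ of them. The additional requirement for $j=3$ excludes at most $pn_r\le p^2/2$.

Put $B=Y+\Phi$ and $f=\one_B/\P(B)$. Then
\[
 \P(B)=\frac{|Y||\Phi|}{p^j}=\frac{|\Phi|\,\E\varphi_0}{pH}=\frac{\kappa\,\E\varphi_0}{pR}.
\]
Hence $|R\,\P(B)-\pi|\lesssim\delta\pi$. Together with \eqref{folner} this proves \eqref{main1}.

Let $\bar f$ be obtained by averaging $f$ over the classes modulo $p$. It is an average of translates of $\varphi_0/\E\varphi_0$. So $\bar f=O(1)$, and \eqref{noise2} gives $\|K\bar f-1\|_2\lesssim\delta p^{-1/2}$.

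\smallskip\emph{The function $Kf$.}
Write $K=\frac1{p'}\sum_rK_r$, where $K_r$ averages over $n\equiv r\pmod p$ and $r$ runs over the allowed classes. There are three kinds of classes.
\begin{itemize}
\item If $W'(r)\not\equiv0\pmod p$, then $W(n)$ is uniformly distributed in a class modulo $p$. So $K_rf=K_r\bar f$.
\item If $r$ is the reduction of $x\in\mathcal C$, then $K_rf=f(\cdot+W(x))$ by \eqref{atom}. By \eqref{folner}, $\|K_rf-f\|_1\le\delta$.
\item Any remaining class occurs only for $j=3$ and comes from a simple root of $W'$. Then $W(n)$ stays in one class modulo $p^2$ and takes each value modulo $p^3$ with probability at most $2/p$. A class modulo $p^2$ contains at most $|\Phi|$ points of $B$, so $K_rf\le2p^2/|Y|=O(1)$.
\end{itemize}
Let $J=\frac1{p'}\sum_rK_rf$, summed over the classes of the second kind. Define
\[
 v=J-R\one_B,\qquad u=Kf-(1-\pi)-J.
\]
Then \eqref{main2} holds, and $\|v\|_1\le\delta\pi+|\pi-R\,\P(B)|\lesssim\delta\pi$. Moreover $\E u=0$, and the list above shows that $u=K\bar f-1+O(1/p)$ pointwise. Thus $\|u\|_2^2\lesssim\delta^2/p$ for large $p$. This completes the proof.
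\end{proof}

We can now imitate a single digit. If $\tau$ is a factor of a term, write $\overline\tau$ for the result of averaging it. Thus $\overline\tau$ is the constant function $\E\tau$ if $\tau$ is a function, and $\overline\sigma=w$.

\begin{lem}\label{lemdigit}
Let $y$ be a digit. There is a sequence of moduli $q$ whose least prime factors tend to infinity, with maps $\tilde y$ from $\Z/q\Z$ to the range of $y$ and, for a Poisson digit, functions $\tilde\sigma\ge0$ of mean one on $\Z/q\Z$, such that the following holds. Put $\tilde\tau=\tau\circ\tilde y$ for a bounded function $\tau$. Then, along the sequence:
\begin{enumerate}
\item[(i)] the law of $\tilde y$ tends to the law of $y$ in total variation;
\item[(ii)] $\P(\tilde y(x+1)\ne\tilde y(x))\to0$;
\item[(iii)] $K\tilde\tau-\overline\tau(\tilde y)\to0$ in probability, for every bounded function $\tau$ and for $\tau=\sigma$.
\end{enumerate}
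\end{lem}

\begin{proof}
For a bounded function $\tau$, part (iii) follows from (i) and \eqref{decay}. For a label with $M$ values, let $q$ be a large prime and let $\tilde y$ record a partition of $\Z/q\Z$ into $M$ nearly equal intervals.

Let $y$ be a Poisson digit with parameters $t,R$. Apply Lemma \ref{lemmain} with $\e\to0$. Select finitely many of its moduli $q_i$, with all prime factors greater than $1/\e$, such that $|\sum_i\pi_i-t|\le\e$. Put
\[
 q=\prod_iq_i,\qquad\tilde y=\sum_i\one_{B_i},\qquad\tilde\sigma=\prod_if_i.
\]
Objects belonging to different $q_i$ are independent. So (i) follows from \eqref{main1} and the Poisson limit theorem, and (ii) follows from \eqref{main1}.

Let $g_i=1-\pi_i+R\one_{B_i}$. Since $\max_i\pi_i\to0$, we have $\prod_ig_i-e^{-t}(1+R)^{\tilde y}\to0$ in probability. It remains to compare $\prod_ig_i$ with $K\tilde\sigma=\prod_iKf_i$. Expanding the product of the functions $g_i+u_i=Kf_i-v_i$, we get
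\[
 \Big\|\prod_iKf_i-\prod_i(g_i+u_i)\Big\|_1\le\prod_i(1+\e\pi_i)-1\to0.
\]
Next, with constants depending on $R$,
\[
 \E g_i^2=1+O(\pi_i),\qquad
 |\E g_iu_i|\le R\,\P(B_i)^{1/2}\|u_i\|_2=O(\sqrt\e\,\pi_i),\qquad
 \E u_i^2\le\e\pi_i.
\]
Therefore
\[
 \Big\|\prod_i(g_i+u_i)-\prod_ig_i\Big\|_2^2
 =\prod_i\E(g_i+u_i)^2-2\prod_i\E g_i(g_i+u_i)+\prod_i\E g_i^2=O_{t,R}(\sqrt\e).
\]
This proves (iii) for $\tau=\sigma$.
\end{proof}

\section{Proof of Theorem \ref{thmmax}}\label{secmax}

By Proposition \ref{propsch} there is a scheme $F$, on digits $y_1,\dots,y_n$, with
\[
 \|F\|\le\e/2\qquad\text{and}\qquad\P(V^*F\ge1)\ge1-\e/2.
\]
Let $\delta>0$. We choose lengths $N_0<N_1<\dots<N_n$ in $\mathcal N$ and pairwise coprime moduli $q_1,\dots,q_n$, in the order $N_0,q_1,N_1,\dots,q_n,N_n$. The length $N_0$ is arbitrary.

Given $N_{i-1}$, let $L_i=\max_{m\le N_{i-1}}|W(a_m)|$. Apply Lemma \ref{lemdigit} to $y_i$, and take $q_i$ so far along the sequence that it is coprime to the earlier moduli and that:
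\begin{enumerate}
\item[(1)] the law of $\tilde y_i$ is within $\delta$ of the law of $y_i$ in total variation;
\item[(2)] outside a set of probability $\delta$, the function $\tilde y_i$ is constant on $[x-L_i,x+L_i]$;
\item[(3)] outside a set of probability $\delta$, we have $|K\tilde\tau_i-\overline\tau_i(\tilde y_i)|\le\delta$ for each of the finitely many factors $\tau_i$ occurring in $F$.
\end{enumerate}
Then choose $N_i\in\mathcal N$ so large that, for every term $\tau_1\cdots\tau_n$ of $F$,
\begin{align}\label{equid}
 \sup_x\Big|A_{N_i}(\tilde\tau_1\cdots\tilde\tau_i)(x)-\prod_{l\le i}K\tilde\tau_l(x)\Big|\le\delta.
\end{align}

Put $Q=q_1\cdots q_n$ and $\mathcal N_0=\{N_0,\dots,N_n\}$. Let $f\ge0$ be the sum of the functions $\tilde\tau_1\cdots\tilde\tau_n$ over the terms of $F$. The variables $\tilde y_1,\dots,\tilde y_n$ are independent on $\Z/Q\Z$. By (1), as $\delta\to0$, their joint law tends to that of $(y_1,\dots,y_n)$ in total variation, and $\E f\to\|F\|$.

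Fix $k$ and a term of type at most $k$. Its factors with index $i>k$ are bounded functions of $\tilde y_i$. Outside the exceptional sets in (2), they are constant on the points $x+W(a_m)$, $m\le N_k$. Hence there
\[
 A_{N_k}(\tilde\tau_1\cdots\tilde\tau_n)(x)=A_{N_k}(\tilde\tau_1\cdots\tilde\tau_k)(x)\prod_{i>k}\tau_i(\tilde y_i(x)).
\]
By \eqref{equid}, (3) and (1), the right side differs from the value of the term at time $k$, evaluated at $\tilde y(x)=(\tilde y_1(x),\dots,\tilde y_n(x))$, by a quantity that tends to zero in probability as $\delta\to0$. Terms of type greater than $k$ have value zero, and their contribution to $A_{N_k}f$ is nonnegative.

Thus, if $\delta$ is small enough, then $\E f\le\e$, and with probability at least $1-\e$ we have
\[
 \max_{0\le k\le n}A_{N_k}f(x)\ge V^*F(\tilde y(x))-\tfrac12\ge\tfrac12.
\]
This proves Theorem \ref{thmmax}.\qed

\section{Proofs of Theorems \ref{thmpoly} and \ref{thmprime}}\label{secerg}

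Let $(W,(a_n))$ be admissible. For a function $g$ on $X$ write
\[
 \mathcal A_Ng(x)=\frac1N\sum_{n=1}^Ng(T^{W(a_n)}x).
\]
Given $\e>0$, take $Q$, $\mathcal N_0$ and $f$ from Theorem \ref{thmmax}, and let $L$ be the maximum of $|W(a_n)|$ over $n\le\max\mathcal N_0$. Choose a multiple $M$ of $Q$ with $2L\le\e M$. By Rokhlin's lemma there is a set $E$ such that $E,TE,\dots,T^{M-1}E$ are disjoint and their union has measure at least $1-\e$.

Let $g=f(i)$ on $T^iE$ for $0\le i<M$, and let $g=0$ elsewhere. Then $\|g\|_{L^1(X)}\le\e$. For $L\le i<M-L$ and $N\in\mathcal N_0$ we have $\mathcal A_Ng=A_Nf(i)$ on $T^iE$. Hence
\[
 \mu\Big\{x\in X:\sup_{N\in\mathcal N}\mathcal A_Ng(x)\ge\tfrac12\Big\}\ge1-3\e.
\]
Let $g_l$ be the function obtained for $\e=4^{-l}$, and put $g_*=\sum_{l\ge1}2^lg_l\in L^1(X,\mu)$. By the Borel--Cantelli lemma, $\sup_{N\in\mathcal N}\mathcal A_Ng_*=\infty$ almost everywhere. Each individual average is finite almost everywhere, so
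\begin{align}\label{final}
 \limsup_{N\in\mathcal N,\ N\to\infty}\mathcal A_Ng_*(x)=\infty\quad\text{for $\mu$--almost every $x\in X$.}
\end{align}
Taking $a_n=n$ proves Theorem \ref{thmpoly}.

For Theorem \ref{thmprime}, let $(a_n)$ enumerate $S$ in increasing order. We check that this sequence is of prime type. For $S=\mathbf P$ this is the prime number theorem in arithmetic progressions. For $S=\mathbf P_h$ we use \cite[Lemma 4.1]{Mi} with the polynomial $x$. It states that, if $1\le c<16/15$ and $h^{-1}$ denotes the inverse function of $h$, then for some $\chi>0$
\[
 \sum_{p\in\mathbf P_h\cap[1,N]}\frac{\log p}{(h^{-1})'(p)}\,e^{2\pi i\xi p}
 =\sum_{p\in\mathbf P\cap[1,N]}\log p\;e^{2\pi i\xi p}+O(N^{1-\chi})
\]
uniformly in $\xi\in[0,1]$. Taking $\xi=a/q$ for $0\le a<q$ shows that the weighted set $\mathbf P_h$ has the same limiting distribution modulo $q$ as the primes. The weight is increasing, so it can be removed by summation by parts. Thus $(a_n)$ is of prime type.

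Finally, we apply \eqref{final} with $\mathcal N$ replaced by the infinite set $\{|S\cap[1,N]|:N\in\mathcal N\}\setminus\{0\}$. This proves Theorem \ref{thmprime}.\qed

\end{document}
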